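# Subresultants and Euclid's algorithm in almost logarithmic depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that over every field, all subresultants of two polynomials of degree at most $n$ are computed by division-free arithmetic circuits of polynomial size and depth $O(\log n\log\log n)$. They therefore have formulas of size $n^{O(\log\log n)}$. The previous bounds, depth $O(\log^2 n)$ and formula size $n^{O(\log n)}$, were those of a general determinant. The new depth bound also holds for the complete extended Euclidean algorithm, for Toeplitz and Hankel determinants, and, with Boolean circuits, for counting the real roots of an integer polynomial. More generally, the characteristic polynomial and adjugate of a matrix of displacement rank $r$ are computed in depth $O(\log n\,(\log r+\log\log n))$.

## 1. Introduction

Let $f,g$ be polynomials in $x$ of degrees $m,m'\le n$. Their subresultants $\operatorname{Sres}_d(f,g)$ are the determinants that express the remainders of Euclid's algorithm, up to scalars, as polynomials in the coefficients of $f$ and $g$. Sylvester's double sums give closed formulas for them in terms of the roots; see D'Andrea, Hong, Krick and Szanto [DHKS]. In general these sums have exponentially many terms.

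How short can a formula for a subresultant be? This is essentially the question of how far Euclid's algorithm can be parallelized.

A *circuit* over a field $K$ has gates $+,-,\times$ of fan-in two and may use constants from $K$. A *formula* is a circuit whose graph is a tree. Each output of a circuit of depth $D$ has a formula of size $O(2^D)$.

### Previous results

Determinants have circuits of polynomial size and depth $O(\log^2 n)$, by Csanky [Cs], Borodin, von zur Gathen and Hopcroft [BGH], Berkowitz [Be] and Chistov [Ch]. This gives the same depth for subresultants, and von zur Gathen [Ga] obtained it for the complete extended Euclidean scheme. Later algorithms for structured matrices reduced the number of processors but not this depth; see [BP].

Andrews and Wigderson [AW] showed that the *last* row of the Euclidean scheme is easier. With unbounded fan-in, the resultant, the gcd and the final Bézout coefficients can be computed in constant depth. Bhattacharjee et al. [BKRRSS] extended the gcd result to large fields of any characteristic.

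This does not extend to the intermediate rows. Ferman [Fe] proved that in characteristic zero, neither Hankel determinants, nor the principal subresultant coefficients, nor the complete scheme have constant-depth circuits of polynomial size. He reports that Andrews and Wigderson obtained his main result independently.

To my knowledge, the best upper bounds for these problems have remained depth $O(\log^2 n)$ and formula size $n^{O(\log n)}$.

### New results

**Theorem 1.** *Over every field, the coefficients of all the subresultants $\operatorname{Sres}_d(f,g)$ and of their Bézout cofactors are computed from the coefficients of $f,g$ by a circuit of size $n^{O(1)}$ and depth*
$$O(\log n\,\log\log n).$$
*In particular, each has a formula of size $n^{O(\log\log n)}$. The same holds for monic $f,g$ given by their roots, and hence for Sylvester's double sums $\operatorname{Sylv}^{p,q}$ with $p+q<\min(m,m')$.*

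Let $Z$ be the $n\times n$ matrix with ones just below the diagonal and zeros elsewhere. For $n\times r$ matrices $P,Q$, there is a unique $M$ with
$$M-ZMZ^{\mathsf T}=PQ^{\mathsf T}.$$
One says that $M$ has *displacement rank* at most $r$, with *generators* $P,Q$ [KKM]. Toeplitz matrices have $r=2$, as do Hankel matrices after their columns are reversed.

**Theorem 2.** *Over every field and for $1\le r\le n$, the characteristic polynomial and adjugate of $M$ are computed from $P,Q$ by a circuit of size $n^{O(1)}$ and depth*
$$O\big(\log n\,(\log r+\log\log n)\big).$$

Euclid's algorithm branches. As usual, we therefore state the next result for *arithmetic networks*, which also have divisions, zero tests, Boolean gates and selection gates, all of bounded fan-in.

**Corollary 3.** *Over every field, all the quotients, remainders and Bézout coefficients of the extended Euclidean algorithm on $f,g$ are computed by an arithmetic network of size $n^{O(1)}$ and depth $O(\log n\log\log n)$.*

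**Corollary 4.** *Let $f,g\in\mathbb Z[x]$ have degree at most $n$ and $n$-bit coefficients. Their subresultants, and the number of distinct real roots of $f$, are computed by logspace-uniform Boolean circuits of bounded fan-in, size $n^{O(1)}$ and depth $O(\log n\log\log n)$. Hence they are computable in space $O(\log n\log\log n)$.*

The resultant depends on all its inputs, so depth $\Omega(\log n)$ is necessary. Theorem 1 is thus optimal up to the factor $\log\log n$, which I have not been able to remove. It also shows that the general determinant is not a polynomial-size projection of subresultants unless it too has formulas of size $n^{O(\log\log n)}$. The exponent in the size bound is large, and no practical speedup is claimed.

### The method

The problems reduce to a Wiener–Hopf factorization of $I-tA(z)$ modulo $t^{n+1}$, where $A$ is a matrix Laurent polynomial. Newton iteration finds this factorization in $\log n$ steps. Each step separates the positive from the negative powers of $z$, and alternating this operation with multiplication costs depth $\log n$ per step. We avoid this cost in two stages.

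In Section 3 we give an iteration that only separates monomials *approximately*, using a constant number of leading bits of their exponents. It is a two-dimensional array of cells whose longest path still has length $O(\log n)$.

In Section 4 we attach to each monomial rounded copies of its exponent, with about $1,2,4,\dots$ significant bits, stored as exponents of new variables. Polynomials are represented by their values. The copy with $h$ bits must be refreshed only once every $h$ steps, and refreshing it takes depth $O(h)$. Each of the $O(\log\log n)$ copies thus contributes depth $O(\log n)$. Only the auxiliary exponents are rounded, and the output is exact.

Working with leading digits is the idea of the integer gcd algorithms of Lehmer [Le] and Schönhage [Sc]. The refresh schedule is modelled on that of Hennie and Stearns [HS]. Factoring according to the slopes of exponents is reminiscent of Kontsevich and Soibelman [KS].

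## 2. Conventions

Logarithms are to base 2, and $n\ge4$. We build circuits out of *compound gates*, which compute $\sum_{i=1}^w u_iv_i$. Here each $u_i,v_i$ is an input, a constant or the value of an earlier gate. Such a gate has size $w$ and *weight* $1+\lceil\log w\rceil$.

Given $r\le n$, call a computation **fast** if its total size is $n^{O(1)}$ and every path has $O(\log n)$ compound gates and total weight $O(\log n\,(\log r+\log\log n))$.

Expanding the gates turns a fast computation into a circuit with the bounds of Theorem 2. Fast computations can be composed a bounded number of times, and polynomially many can be run in parallel.

**Lemma 5.** *If polynomials over $K$ have a fast computation over an extension of $K$ of degree $\delta=O(\log n)$, then they have one over $K$.*

*Proof.* Work with coordinates in a $K$-basis containing $1$. A gate of size $w$ is replaced by two layers of gates: products of coordinates, followed by linear combinations of at most $w\delta^2$ such products. This adds weight $O(\log\log n)$ for each of the $O(\log n)$ gates on a path. ∎

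We may therefore assume that $|K|>n^C$ for any fixed constant $C$.

**Lemma 6.** *Consider $r\times r$ matrices of Laurent polynomials in at most two variables, with exponents bounded by $n^{O(1)}$, given by their coefficients. Sums and products of $n^{O(1)}$ such matrices have fast computations. So does $F^{-1}\bmod t^{n+1}$, if $F$ is polynomial in $t$ and $F\equiv I\pmod t$.*

*Proof.* Sums are immediate. For products, evaluate on a grid of $n^{O(1)}$ points with nonzero coordinates, multiply the values along a balanced binary tree, and interpolate. A path has two gates of weight $O(\log n)$ and $O(\log n)$ gates of weight $O(1+\log r)$. For inverses, use $F^{-1}\equiv\sum_{e=0}^n(I-F)^e$. ∎

Let $\mathbb A$ be the ring of $r\times r$ matrices whose entries are polynomials over $K$ in the inputs. The next two sections prove the following statement.

**Proposition 7.** *Let $A(z)=\sum_{|k|\le n}A_kz^k$, where the $A_k$ are $r\times r$ matrices of inputs. There is a fast computation of the coefficients of some $W\in\mathbb A[t,z^{-1}]$, of degree $n^{O(1)}$, such that $W\equiv I\pmod t$ and*
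$$W\cdot(I-tA)\bmod t^{n+1}\quad\text{contains no negative power of }z.$$

## 3. Factorization by approximate splittings

Let $\ell$ be the least integer with $2^\ell>n$. Put
$$J=2\ell+2,\qquad \eta_j=(-1)^j\,2^{\ell+1-j}.$$

For a Laurent polynomial $F$ over $\mathbb A$, let $\operatorname{supp}F\subset\mathbb Z^2$ be the set of exponents $(e,k)$ of $t,z$ in its monomials. If $F$ has further variables, their exponents are ignored in this definition.

Define convex cones
$$\mathcal C_j=\{(e,k): -e\le k/\eta_j\le e/2\},\qquad \mathcal D_j=\{(e,k): -e\le k/\eta_j\le 0\}.$$
On $\mathcal D_j$ we have $k\le0$ if $j$ is even, and $k\ge0$ if $j$ is odd.

The *$(i,j)$-coordinates* of $(e,k)$ are
$$x=\frac{e}{2^i},\qquad y=\frac{k}{2^i\eta_j}.$$
Since $\eta_{j+1}=-\eta_j/2$, in these coordinates
$$\mathcal C_j=\{-x\le y\le x/2\},\quad \mathcal D_j=\{-x\le y\le0\},\quad \mathcal C_{j+1}=\{-x/4\le y\le x/2\}.\tag{1}$$
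Thus $\mathcal C_j=\mathcal D_j\cup\mathcal C_{j+1}$. The overlap of the two pieces is what will allow approximation. When $(i,j)$ is understood, $\mathcal S[\alpha,\beta]$ denotes the part of a cone $\mathcal S$ on which $\alpha\le x\le\beta$.

### The array

There is one *cell* $(i,j)$ for each $0\le i<\ell$ and $0\le j<J$. It receives four polynomials
$$(U,V,R,\Delta)=(U_{ij},V_{ij},R_{ij},\Delta_{ij}).$$
It forms
$$E=R+U\Delta V,\tag{2}$$
chooses a splitting $E=X+Y+H$, and outputs
$$\begin{aligned}
U_{i+1,j}&=U-XU, &\qquad R_{i+1,j}&=H-XE-EY+XY+XEY,\\
V_{i+1,j}&=V-VY, & \Delta_{i,j+1}&=-VY.
\end{aligned}\tag{3}$$
The boundary values are
$$U_{0j}=V_{0j}=I,\qquad R_{0j}=0,\qquad \Delta_{00}=-tA,\qquad \Delta_{i0}=0\quad(i>0).$$

Cell $(i,j)$ needs only the outputs of cells $(i-1,j)$ and $(i,j-1)$, so we execute it at *time* $i+j$.

Call the splitting **admissible** if, in $(i,j)$-coordinates,
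$$\operatorname{supp}X\subset\mathcal D_j[1,4],\qquad \operatorname{supp}Y\subset\mathcal C_{j+1}[1,4],\qquad \operatorname{supp}H\subset\mathcal C_j[2,16].\tag{4}$$
We will maintain the following conditions, also in $(i,j)$-coordinates:
$$\begin{aligned}
\operatorname{supp}U_{ij}&\subset\mathcal D_j[0,4],&\qquad \operatorname{supp}R_{ij}&\subset\mathcal C_j[1,16],\\
\operatorname{supp}V_{ij}&\subset\mathcal C_{j+1}[0,4],& \operatorname{supp}\Delta_{ij}&\subset\mathcal C_j[1,8].
\end{aligned}\tag{5}$$
The boundary values satisfy (5), because $n<\eta_0/2$.

**Lemma 8.** *If the inputs of cell $(i,j)$ satisfy (5), then $\operatorname{supp}E\subset\mathcal C_j[1,16]$. If moreover the splitting is admissible, then each output is supported in $\mathcal C_j[0,24]$ and satisfies (5) for its own indices. This remains true for polynomials with further variables.*

*Proof.* The support of a sum lies in the union of the supports, and that of a product lies in their sum. The cones are closed under addition. So (1), (2) and (5) give the claim about $E$.

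By (3) and (4), the outputs have the following supports, in $(i,j)$-coordinates:
$$U_{i+1,j}:\ \mathcal D_j[0,8],\qquad V_{i+1,j}:\ \mathcal C_{j+1}[0,8],\qquad R_{i+1,j}:\ \mathcal C_j[2,24],\qquad \Delta_{i,j+1}:\ \mathcal C_{j+1}[1,8].$$
Increasing $i$ by one halves $x$, and increasing $j$ leaves $x$ unchanged. This gives (5). ∎

**Lemma 9.** *Suppose that all splittings are admissible, and write $U_j=U_{\ell j}$. Then*
$$W=U_{J-2}\cdots U_2U_0$$
*has the algebraic properties required in Proposition 7.*

*Proof.* By Lemma 8, the conditions (5) hold throughout. Put $G_{ij}=I+\sum_{i'<i}\Delta_{i'j}$. From (3) we get $V_{ij}=G_{i,j+1}$. We claim that
$$U_{ij}\,G_{ij}\,V_{ij}=I+R_{ij}.\tag{6}$$
This is clear for $i=0$. If it holds for $i$, then $U_{ij}G_{i+1,j}V_{ij}=I+E$ by (2). Hence
$$\begin{aligned}
U_{i+1,j}G_{i+1,j}V_{i+1,j}&=(I-X)(I+E)(I-Y)\\
&=I+(E-X-Y)-XE-EY+XY+XEY=I+R_{i+1,j}.
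\end{aligned}$$

Now write $G_j=G_{\ell j}$, so that $G_0=I-tA$, and work modulo $t^{n+1}$. Every $X$ and every $\Delta$ is divisible by $t$. So all $U_j$ and $G_j$ are congruent to $I$ modulo $t$, and are invertible.

By (5), $R_{\ell j}$ is divisible by $t^{2^\ell}$, and so it vanishes. Thus (6) reads $U_jG_jG_{j+1}=I$. Using this for $j$ and for $j+1$ gives
$$U_jG_j=G_{j+1}^{-1}=G_{j+2}U_{j+1}.$$
Apply this identity for $j=0,2,\dots,J-2$ to obtain
$$WG_0=G_J\,U_{J-1}\cdots U_3U_1.\tag{7}$$

Since $\operatorname{supp}U_j\subset\mathcal D_j$, the $U_j$ with $j$ even have no positive power of $z$, and those with $j$ odd have no negative power. An exponent $(e,k)$ of $G_J$ with $e\le n$ lies in $\mathcal C_J$, so
$$|k|\le e|\eta_J|\le n2^{-\ell-1}<1,$$
and $k=0$. Hence $W\in\mathbb A[t,z^{-1}]$, and the right side of (7) has no negative power of $z$.

Finally, by (5) the exponents of $U_j$ satisfy $e\le 2^{\ell+2}$ and $|k|\le2^{\ell+1}e$. So $W$ has degree $n^{O(1)}$. ∎

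## 4. Executing the array in small depth

### 4.1. Rounded copies of the exponents

For $p\in\mathbb Z^2$ with $(i,j)$-coordinates $(x,y)$, put $\|p\|_{ij}=\max(|x|,|y|)$. For an integer $h\ge0$, let $\Lambda_{ij}(h)$ be the lattice of those $p\in\mathbb Z^2$ with $x,y\in2^{-h}\mathbb Z$. Explicitly,
$$\Lambda_{ij}(h)=2^{\max(0,\,i-h)}\mathbb Z\times2^{\max(0,\,i+\ell+1-j-h)}\mathbb Z.\tag{8}$$

To *round* $p\in\mathbb Z^2$ to this lattice, round each of its two entries down. This moves $p$ by at most $2^{-h}$ in the norm $\|\cdot\|_{ij}$. (An entry whose spacing in (8) is 1 does not move.)

If $(i',j')$ is $(i-1,j)$ or $(i,j-1)$, then
$$\|p\|_{ij}\le2\|p\|_{i'j'},\qquad \Lambda_{i'j'}(h)\subset\Lambda_{ij}(h+1).\tag{9}$$

Let $b$ be the least integer with $2^b\ge\ell+J$. Then $2^b=O(\log n)$, and all times are less than $2^b$.

Introduce variables $t_a,z_a$ for the *levels* $a=0,\dots,b$, with $(t_b,z_b)=(t,z)$. A monomial in these variables has an exponent
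$$\mathbf p=(p_0,\dots,p_b)\in(\mathbb Z^2)^{b+1}.$$
Its *true exponent* $p_b$ is the one recorded by $\operatorname{supp}$. Let $\pi$ be the ring homomorphism that sets $t_a=z_a=1$ for all $a<b$.

The **lifted array** works with Laurent polynomials over $\mathbb A$ in all these variables. It uses the same boundary values and the same formulas (2) and (3), together with two rules for cell $(i,j)$ at time $s=i+j$.

**Refresh rule.** Before computing $E$, modify every monomial of the four inputs, keeping its coefficient. For each $a<b$ with $2^a\mid s$, in decreasing order of $a$, replace $p_a$ by the rounding of $p_{a+1}$ to $\Lambda_{ij}(8\cdot2^a)$. At time $0$ this refreshes every level $a<b$.

**Splitting rule.** For a term of $E$, let $(\tilde x,\tilde y)$ be the $(i,j)$-coordinates of $p_0$. Assign the term

- to $H$ if $\tilde x>3$;
- to $X$ if $\tilde x\le3$ and $\tilde y\le-1/8$;
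- to $Y$ if $\tilde x\le3$ and $\tilde y>-1/8$.

**Lemma 10.** *Every exponent $\mathbf p$ occurring in $E$ or in an output of cell $(i,j)$ satisfies, for $0\le a\le b$,*
$$\|p_a-p_b\|_{ij}<\tfrac18,\qquad p_a\in\Lambda_{ij}(9\cdot2^a).$$

*Proof.* An exponent of $E$, $X$, $Y$ or $H$ is a sum of at most three exponents of the refreshed inputs. By (3), an exponent of an output is a sum of at most nine.

Fix $a<b$, and let $s_a\in[0,2^a)$ be the residue of $s$ modulo $2^a$. We show by induction on $s$ that the exponents of the refreshed inputs satisfy
$$\|p_a-p_{a+1}\|_{ij}\le18^{s_a}\,2^{-8\cdot2^a},\qquad p_a\in\Lambda_{ij}(8\cdot2^a+s_a).\tag{10}$$

If $s_a=0$, then $p_a$ has just been obtained by rounding the current value of $p_{a+1}$, and (10) holds.

If $s_a>0$, then $s>0$, and the refresh changes neither $p_a$ nor $p_{a+1}$. A boundary input at such a time is $I$ or $0$, for which (10) is trivial. Any other input is an output of a cell at time $s-1$. Its exponents are sums of at most nine exponents that satisfy (10) in that cell, with $s_a-1$ in place of $s_a$. Now (9) gives (10).

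Finally, let $\mathbf p$ be a sum of at most nine exponents satisfying (10). For $a<b$ we get $p_a\in\Lambda_{ij}(9\cdot2^a)$ and
$$\|p_a-p_{a+1}\|_{ij}\le9\cdot18^{2^a-1}\,2^{-8\cdot2^a}=\tfrac12\left(\tfrac{18}{256}\right)^{2^a}\le\tfrac12\,8^{-2^a}.$$
The sum of these bounds over all $a$ is at most $1/14$, which proves the first assertion. For $a=b$, the second assertion holds because $\Lambda_{ij}(9\cdot2^b)=\mathbb Z^2$ by (8). ∎

**Lemma 11.** *In the lifted array, (5) holds throughout and every splitting is admissible. Applying $\pi$ gives a run of the array of Section 3 with admissible splittings.*

*Proof.* We use induction on time. Suppose that the inputs of a cell satisfy (5). Refreshing does not change true exponents, so (5) still holds afterwards.

By Lemma 8, the true exponent of a term of $E$ has coordinates $(x,y)$ with $1\le x\le16$ and $-x\le y\le x/2$. By Lemma 10, $|x-\tilde x|<1/8$ and $|y-\tilde y|<1/8$. There are three cases.

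- If the term goes to $H$, then $x\ge2$.
- If it goes to $X$, then $x\le4$ and $y\le0$.
- If it goes to $Y$, then $x\le4$ and $y\ge-1/4\ge-x/4$.

By (1), the splitting is admissible. Lemma 8 then gives (5) for the outputs.

For the last statement, $\pi$ is a ring homomorphism, refreshing $F$ does not change $\pi(F)$, and $\operatorname{supp}\pi(F)\subset\operatorname{supp}F$. ∎

### 4.2. Representation by values

By Lemmas 8 and 11, the true exponents of $E$ and of the outputs of cell $(i,j)$ have norm at most 24. By Lemma 10, their exponents $\mathbf p$ therefore lie in the set
$$\mathcal B_{ij}=\prod_{a=0}^b\big\{p\in\Lambda_{ij}(9\cdot2^a):\ \|p\|_{ij}\le25\big\},$$
which does not depend on the inputs.

In $\mathcal B_{ij}$, each of the two entries of $p_a$ ranges over an arithmetic progression. By (8), its difference is at most $2^{2\ell}$. Its length is at most
$$50\cdot2^{9\cdot2^a}+1\le N_a,\qquad\text{where } N_a=2^{15\cdot2^a}.$$

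Choose $\theta\in K^*$ whose multiplicative order, possibly infinite, exceeds $L=2^{2\ell}N_b=n^{O(1)}$. At most $L^2$ elements have order at most $L$, so $\theta$ exists by our assumption on $|K|$. Put
$$\Omega_a=\{\theta^\mu:0\le\mu<N_a\},\qquad \Omega=\prod_{a=0}^b\Omega_a^2.$$
For $0\le c\le b$,
$$\prod_{a=0}^c|\Omega_a|^2<2^{60\cdot2^c}.\tag{11}$$
In particular $|\Omega|=n^{O(1)}$.

The *table* of a Laurent polynomial is the list of its values on $\Omega$. Each value is an $r\times r$ matrix.

Call an $\mathbb A$-linear map $\Phi$ **$c$-local** if it either deletes a monomial or changes only its exponents $p_0,\dots,p_c$, according to a rule that depends only on $p_0,\dots,p_c$.

**Lemma 12.** *Let $F$ have its exponents in $\mathcal B_{ij}$.*

1. *Each coefficient of $F$ is a $K$-linear combination of the values in its table.*
2. *If $\Phi$ is $c$-local, then each value in the table of $\Phi(F)$ is a $K$-linear combination of fewer than $2^{60\cdot2^c}$ values in the table of $F$.*

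*The scalars in these combinations do not depend on $F$.*

*Proof.* Consider a Laurent polynomial in one variable whose exponents lie in a given progression of difference $u\le2^{2\ell}$ and length at most $N_a$. It is a fixed monomial times a polynomial of degree less than $N_a$ in the $u$-th power of the variable. The elements of $\Omega_a$ are nonzero and have distinct $u$-th powers. So Lagrange interpolation recovers the coefficients from the values on $\Omega_a$. Applying this to each variable in turn proves part 1.

For part 2, fix $\omega\in\Omega$ and substitute its coordinates for the variables of levels above $c$. This substitution commutes with $\Phi$, because $\Phi$ is $c$-local. Interpolate the resulting specialization of $F$ from its values on $\prod_{a\le c}\Omega_a^2$, apply $\Phi$, and evaluate at the remaining coordinates of $\omega$. The composite of these three maps is a fixed linear form in those values, and (11) bounds their number. ∎

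### 4.3. Proof of Proposition 7

Execute the lifted array on tables.

At time $0$, the refreshed $\Delta_{00}$ is a sum of $2n+1$ known monomials with coefficients $-A_k$. Its table is computed by one layer of gates of weight $O(\log n)$. The other boundary inputs are constants, and refreshing does not change them.

For $s>0$, let $2^{\nu(s)}$ be the largest power of 2 dividing $s$, so that $\nu(s)<b$. A cell at time $s$ performs a bounded number of operations, of three kinds.

- **Refreshing, for $s>0$.** This is a $(\nu(s)+1)$-local map applied to outputs of preceding cells. By Lemma 12, it takes one layer of weight $O(2^{\nu(s)})$.
- **Splitting.** The maps $E\mapsto X$, $E\mapsto Y$ and $E\mapsto H$ are $0$-local. Each takes one layer of weight $O(1)$.
- **Addition and multiplication.** These are done separately at each point of $\Omega$. Each takes one layer of weight $O(1+\log r)$.

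A path meets at most one cell at each time. It therefore has $O(2^b)=O(\log n)$ gates. Since
$$\sum_{0<s<2^b}2^{\nu(s)}=b\,2^{b-1}=O(\log n\log\log n),$$
its total weight is $O(\log n\,(\log r+\log\log n))$. There are $O(\log^2n)$ cells, each of size polynomial in $|\Omega|$ and $r$. So the computation is fast.

By part 1 of Lemma 12, one more layer of weight $O(\log n)$ gives the coefficients of all the $\pi(U_{\ell j})$. By Lemmas 11 and 9, the product of those with $j$ even, in decreasing order of $j$, is a valid $W$. Lemma 6 computes this product. ∎

## 5. Matrices of low displacement rank

For a matrix Laurent polynomial $F=\sum F_kz^k$, let
$$T(F)=(F_{u-v})_{u,v\ge0}$$
be the semi-infinite block Toeplitz matrix. Such matrices are banded, so their products are defined.

We have $T(FG)_{uv}=\sum_{l\in\mathbb Z}F_{u-l}G_{l-v}$, whereas $T(F)T(G)$ keeps only the terms with $l\ge0$. Hence
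$$T(FG)=T(F)T(G)\quad\text{if $F$ has no positive, or $G$ no negative, power of $z$.}\tag{12}$$

**Proposition 13.** *For $A$ as in Proposition 7, the blocks $(T(A)^e)_{uv}$ with $0\le e,u,v\le n$ have a fast computation.*

*Proof.* This is the classical Wiener–Hopf method. Work modulo $t^{n+1}$ and put $B=W(I-tA)$. By the geometric series, $W^{-1}$ has no positive power of $z$, and $B^{-1}$ has no negative power.

By (12), $T(I-tA)=T(W^{-1})T(B)$, and these two factors have inverses $T(W)$ and $T(B^{-1})$. Thus
$$\sum_{e=0}^nt^e\,T(A)^e=T(B^{-1})\,T(W).$$
Block $(u,v)$ of the right side is
$$\sum_{l=0}^{\min(u,v)}(B^{-1})_{u-l}\,W_{l-v}.$$
It has a fast computation by Proposition 7 and Lemma 6. ∎

**Proof of Theorem 2.** Number rows from $0$, and let $P_u,Q_u$ be the rows of $P,Q$. Put
$$P(z)=\sum_uP_uz^u,\qquad Q^*(z)=\sum_uQ_u^{\mathsf T}z^{-u}.$$
Since $M=\sum_{l\ge0}Z^lPQ^{\mathsf T}(Z^{\mathsf T})^l$, the matrix $M$ is the leading $n\times n$ block of $T(P(z))\,T(Q^*)$.

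For $1\le k\le n$, let $M_k$ be the leading $k\times k$ block of $M$. The projection onto the first $k$ coordinates is $\Pi_k=I-T(z^k)T(z^{-k})$. Define
$$\alpha=\begin{pmatrix}1&-z^k\end{pmatrix},\qquad \beta=\begin{pmatrix}P(z)\\ z^{-k}P(z)\end{pmatrix}.$$
By (12),
$$\widetilde M_k:=\Pi_k\,T(P(z))\,T(Q^*)=T(\alpha)\,T(\beta)\,T(Q^*).$$
Only the first $k$ rows of $\widetilde M_k$ can be nonzero. So the leading $k\times k$ block of $\widetilde M_k^{\,e}$ is $M_k^e$.

Now take the matrix of size $r+3$, with diagonal blocks of sizes $1,2,r$,
$$A=\begin{pmatrix}0&\alpha&0\\0&0&\beta\\Q^*&0&0\end{pmatrix}.$$
Group the coordinates of $T(A)$ according to these three blocks. The first diagonal block of $T(A)^{3e}$ is then $\widetilde M_k^{\,e}$. Apply Proposition 13 with parameters $3n$ and $r+3$, for all $k$ in parallel. This gives a fast computation of all $M_k^e$ with $k,e\le n$.

We finish with Chistov's identity [Ch]. By Cramer's rule, the last diagonal entry of $(I-tM_k)^{-1}$ is $\det(I-tM_{k-1})/\det(I-tM_k)$. Therefore
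$$\det(I-tM)\equiv\Bigg(\prod_{k=1}^n\ \sum_{e=0}^n(M_k^e)_{k-1,k-1}\,t^e\Bigg)^{-1}\pmod{t^{n+1}}.$$
Lemma 6 now computes $\det(I-tM)=\sum_{e=0}^nc_et^e$, which is the reversed characteristic polynomial. By the Cayley–Hamilton theorem,
$$\operatorname{adj}M=(-1)^{n-1}\sum_{e=0}^{n-1}c_{n-1-e}M^e.$$
The whole computation is fast. Its outputs are polynomials with integer coefficients in the entries of $P,Q$, so Lemma 5 removes the assumption on $|K|$. ∎

## 6. Subresultants and Euclid's algorithm

Suppose that a square matrix $S$ consists of $c$ Toeplitz blocks stacked vertically. Then $S-ZSZ^{\mathsf T}$ vanishes outside the first column and the first row of each block. So $S$ has generators with $c+1$ columns, whose entries are constants, entries of $S$, or differences of two entries of $S$.

**Proof of Theorem 1.** The subresultant $\operatorname{Sres}_d(f,g)$ is defined for $0\le d<\min(m,m')$, and also for $d=\min(m,m')$ when $m\ne m'$.

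Let $S_d$ be the square matrix of size $m+m'-d$ whose rows are the coefficient vectors, in the basis $1,w,w^2,\dots$, of
$$w^i(w-x)\ \ (0\le i<d),\qquad w^if(w)\ \ (0\le i<m'-d),\qquad w^ig(w)\ \ (0\le i<m-d).$$
Lemma 1 of [DHKS] states that
$$\operatorname{Sres}_d(f,g)=(-1)^{d+(m-d)(m'-d)}\det S_d.\tag{13}$$
The matrix $S_d$ is a stack of at most three Toeplitz blocks, so Theorem 2 applies with $r\le4$. The polynomial (13) has degree at most $d$ in $x$. Computing it at $d+1$ values of $x$ and interpolating gives its coefficients.

The Bézout cofactors $u_d,v_d$ are characterized, for generic $f,g$, by
$$u_df+v_dg=\operatorname{Sres}_d(f,g),\qquad \deg u_d<m'-d,\qquad \deg v_d<m-d.$$
To find them, multiply the identity
$$S_d\,(1,x,x^2,\dots)^{\mathsf T}=(0,\dots,0,\ f,xf,\dots,\ g,xg,\dots)^{\mathsf T}$$
by the first row of $\operatorname{adj}S_d$. The left side becomes $\det S_d$.

The entries of that row after the first $d$ do not depend on $x$. Indeed, once the first column of $S_d$ is deleted, its first $d$ rows consist of a unitriangular block followed by zeros. Up to the sign in (13), these entries are therefore the coefficients of $u_d$ and $v_d$, and Theorem 2 computes them.

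If the roots are given, first compute the coefficients of $f,g$ by Lemma 6. Sylvester's formula [DHKS, Theorem 1] states that
$$\operatorname{Sylv}^{p,q}=(-1)^{p(m-d)}\binom dp\operatorname{Sres}_d(f,g),\qquad d=p+q,$$
which gives the double sums.

All these computations are fast, and they run in parallel for all $d$. Lemma 5 again covers small fields. ∎

**Proof of Corollary 3.** We can treat all pairs of degrees in parallel and select the right one. The case of a constant polynomial is trivial, so assume $m\ge m'\ge1$. Let $\sigma_d$ be the coefficient of $x^d$ in $\operatorname{Sres}_d(f,g)$.

We use the fundamental property of subresultants [GG, Chapter 6]. For $d<m'$, a remainder of degree $d$ occurs if and only if $\sigma_d\ne0$. In that case the monic remainder and its Bézout coefficients are $(\operatorname{Sres}_d,u_d,v_d)/\sigma_d$.

Test the $\sigma_d$ for zero, and number the nonzero ones by Boolean prefix sums, in depth $O(\log n)$. Together with $f$ and $g$ made monic, this gives the sequence $\bar\rho_0,\bar\rho_1,\dots$ of monic remainders and their Bézout coefficients.

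Next perform in parallel the divisions
$$\bar\rho_{i-1}=\bar q_i\bar\rho_i+\gamma_{i+1}\bar\rho_{i+1}.$$
For each possible pair of degrees, division by a monic polynomial reduces to inverting its reversal as a power series. So Lemmas 5 and 6 apply.

The ordinary remainders and quotients are $\rho_i=\lambda_i\bar\rho_i$ and $q_i=(\lambda_{i-1}/\lambda_i)\bar q_i$. Here $\lambda_0,\lambda_1$ are the leading coefficients of $f,g$, and $\lambda_{i+1}=\lambda_{i-1}\gamma_{i+1}$. Each $\lambda_i$ is a product of $O(n)$ known scalars, computed in depth $O(\log n)$. The Bézout coefficients are scaled by the same $\lambda_i$. ∎

Padé approximants and minimal linear recurrences are read off from a row of this scheme [GG, Chapters 5 and 12], so they have the same depth bound.

**Proof of Corollary 4.** By Hadamard's inequality, the subresultant coefficients have $O(n^2)$ bits. It therefore suffices to compute them modulo $O(n^2)$ primes $p$ with $n^C<p\le n^{O(1)}$. Conversion to and from Chinese remainder representation, and iterated integer multiplication, have uniform Boolean circuits of polynomial size and logarithmic depth [HAB].

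For each $p$, use the fast computation of Theorem 1 over $\mathbb F_p$. A compound gate of size $w$ has Boolean depth $O(\log w+\log\log n)$. To see this, multiply the $O(\log n)$-bit residues, add the products by carry-save addition, and reduce modulo $p$ using a precomputed approximation of $1/p$. A path has $O(\log n)$ compound gates and weight $O(\log n\log\log n)$, so its Boolean depth is $O(\log n\log\log n)$.

The construction is logspace-uniform. Gates, points of $\Omega$ and elements of $\mathcal B_{ij}$ are indexed by $O(\log n)$ bits. The primes and $\theta$ are found by exhaustive search. Each constant is an explicit sum of polynomially many products of powers of evaluation points and coefficients of Lagrange polynomials. These coefficients are computable in logarithmic space, since Kronecker substitution reduces them to iterated integer multiplication.

The number of distinct real roots of $f$ is given by the generalized Sturm rule [BPR, Chapter 4]. It is a sum with one term in $\{0,\pm1\}$ for each pair of consecutive nonzero members of the list formed by the leading coefficients of $f,f'$ and the $\sigma_d(f,f')$. Each term is determined by the two signs and by the indices and degree modulo 4. This takes additional depth $O(\log n)$.

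Finally, uniform circuits of depth $D\ge\log n$ can be evaluated in space $O(D)$ [Bo]. ∎

**Remark (Schur polynomials).** Let $\lambda$ be a partition contained in an $n\times n$ square, with $r$ distinct parts. Its Jacobi–Trudi matrix $(h_{\lambda_i-i+j})$ is a stack of $r$ Toeplitz blocks, and Lemma 6 computes the $h_k$. Hence $s_\lambda(x_1,\dots,x_n)$ has formulas of size $n^{O(\log r+\log\log n)}$. By contrast, Schur polynomials with many well-separated parts are as hard for formulas as the determinant [CKLMSS].

## 7. The dependence on the displacement rank

The term $\log n\log r$ in Theorem 2 is also the depth of the standard circuit for a product of $n$ matrices of size $r$. The next proposition explains why it appears. It is a block analogue of Ferman's degeneration of the Hankel determinant to the continuant [Fe].

**Proposition 14.** *Over an infinite field, a product $B_1\cdots B_m$ of $r\times r$ matrices can be computed from polynomially many adjugates, evaluated in parallel, of matrices of size $r(m+1)$ and displacement rank at most $2r$. The additional depth is $O(\log(rm))$.*

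*Proof.* Put $\Gamma_{2i}=I$ and $\Gamma_{2i-1}=B_i$, and let
$$\Gamma=\big(\varepsilon^{-(i+j)^2}\,\Gamma_{i+j}\big)_{0\le i,j\le m}.$$
After permuting rows and columns, $\Gamma$ is an $r\times r$ array of Toeplitz blocks. Its displacement is then supported in $r$ rows and $r$ columns, which gives generators with $2r$ columns.

Let $D=\operatorname{diag}(\varepsilon^{2i^2}I)$. Then
$$D\Gamma D=\big(\varepsilon^{(i-j)^2}\,\Gamma_{i+j}\big)=I+N,\qquad N\equiv0\pmod\varepsilon.$$
Block $(0,m)$ of $(I+N)^{-1}$ is a sum over walks from $0$ to $m$ with nonzero steps. Each walk carries $\varepsilon$ to the power of the sum of the squares of its steps. That sum is at least $m$, with equality only for the walk $0,1,\dots,m$.

Since $\det(I+N)\equiv1\pmod\varepsilon$, it follows that
$$\big(\operatorname{adj}(D\Gamma D)\big)_{0,m}=(-\varepsilon)^mB_1\cdots B_m+O(\varepsilon^{m+1}).$$
The left side is a known power of $\varepsilon$ times $(\operatorname{adj}\Gamma)_{0,m}$. It is a polynomial in $\varepsilon$ of degree $(rm)^{O(1)}$, so interpolation recovers the product. ∎

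For $\log n\le r\le\sqrt n$, Theorem 2 gives depth $O(\log n\log r)$. By Proposition 14, any asymptotic improvement in this range would also improve the standard depth bound for iterated matrix multiplication.

For bounded $r$, it remains open whether the factor $\log\log n$ can be removed, and in particular whether subresultants have formulas of polynomial size.
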